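\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\ang}[1]{\langle #1\rangle}

\begin{document}

\title{Foliations with Exact Leafwise Volume\\ that Underlie no Poisson Structure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Bertelson found foliations with open leaves that are leafwise almost symplectic but come from no Poisson structure, the obstruction being one of volume. We produce such foliations for which the volume obstruction vanishes as well. One is given by a submersion with connected, mutually diffeomorphic fibers. Others have all their leaves dense, remain examples after perturbation, and occur in every almost contact class of every closed $5$-manifold. The new obstruction is that an open symplectic $4$-manifold of bounded geometry contains no smoothly embedded sphere of positive self-intersection.
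\end{abstract}

\section*{Introduction}

A regular Poisson structure amounts to a foliation together with a smooth family of symplectic forms on its leaves. Which foliations occur? There must of course be a leafwise nondegenerate $2$-form. If no leaf is compact, Gromov's h-principle \cite{Gr} then makes each leaf symplectic, and the question is whether the forms can be chosen coherently.

Bertelson \cite{B1} showed that they cannot always. Her main example is a submersion onto an interval whose fibers are open, connected and diffeomorphic to one another. There, as in her other examples, a leafwise symplectic form would have to be exact, and Stokes's theorem, applied to a primitive of its top power, gives a contradiction. What these arguments really exclude is an \emph{exact leafwise volume form}. They are foliated counterparts of the elementary cohomological obstruction on closed manifolds. This leaves room for a natural foliated version of Gromov's theorem, since a connected oriented manifold is open precisely when it has an exact volume form: is a leafwise almost symplectic foliation with an exact leafwise volume form always Poisson?

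We show that it is not, already in the setting of Bertelson's main example. \emph{There is a submersion $M^5\to\R$ with open, connected, mutually diffeomorphic fibers, with trivial vertical tangent bundle and with an exact leafwise volume form, that carries no leafwise symplectic form.} On closed manifolds the phenomenon is widespread. \emph{Every cooriented hyperplane field on a closed, connected, oriented $5$-manifold is homotopic to a foliation with dense leaves and an exact leafwise volume form, such that neither it nor any nearby foliation is Poisson.} Both results come from an obstruction that can be read on a compact part of a single leaf: \emph{on a closed regular Poisson manifold of rank four, no noncompact leaf contains a sphere of positive self-intersection.}

Much of the work since \cite{B1} concerns existence. There are h-principles on open manifolds and on manifolds with boundary \cite{B2,FF,BM}, and constructions on closed manifolds, among them Mitsumatsu's on $S^5$ \cite{Mi,GT}. Holomorphic curves have been used to obstruct leafwise symplectic forms that extend to \emph{closed} forms on the ambient manifold \cite{GNT}; we make no such assumption. We know of no earlier leafwise almost symplectic foliation with an exact leafwise volume form that is not Poisson.

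Our obstruction descends from Taubes's constraints on closed symplectic $4$-manifolds \cite{T1,T2}. The closest noncompact result is that of Kronheimer and Mrowka \cite{KM}, who extended those constraints to asymptotically flat almost K\"ahler ends, such as cones on contact manifolds. That symplectic fillings contain no sphere of positive self-intersection is also known; see for instance \cite{HL}. The ends of a leaf, however, need be neither asymptotically flat nor convex, and all we assume about them is bounded geometry.

\section{Preliminaries}

\subsection{Terminology}

Manifolds and foliations are smooth. We follow \cite{B1} in writing $d_\F$ for the exterior derivative along the leaves of a foliation $\F$. A nondegenerate section of $\Lambda^2T^*\F$ is a \emph{leafwise almost symplectic form}. It is \emph{leafwise symplectic} if it is $d_\F$-closed, and we call $\F$ \emph{Poisson} if such a form exists. An \emph{exact leafwise volume form} is a nowhere vanishing tangential form of top degree that can be written $d_\F\gamma$. By Stokes's theorem, its existence rules out compact leaves. A foliation is \emph{minimal} if all its leaves are dense.

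A \emph{sphere} in a $4$-manifold is a smoothly embedded $2$-sphere, not assumed symplectic. Its \emph{square} is its self-intersection number. Symplectic manifolds carry the symplectic orientation.

\begin{dfn}
A symplectic manifold $(X,\omega)$ has \emph{bounded geometry} if, for some compatible almost complex structure $J$, the metric $\omega(\cdot,J\cdot)$ is complete, with bounded sectional curvature and positive injectivity radius.
\end{dfn}

This property survives any modification on a compact set, such as a blow-up. It holds for every leaf of a leafwise symplectic foliation on a closed manifold, as one sees by choosing a compatible complex structure on $T\F$.

\subsection{Description of the results}

The first statement strengthens the main example of \cite{B1}.

\begin{thm}\label{A}
There is a $5$-manifold $M$ with a submersion $M\to\R$ whose foliation $\F$ by fibers has the following properties.
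\begin{enumerate}
\item[i)] All leaves are diffeomorphic to the same connected open $4$-manifold.
\item[ii)] The bundle $T\F$ is trivial. In particular $\F$ is leafwise almost symplectic.
\item[iii)] There is an exact leafwise volume form.
\item[iv)] There is no leafwise symplectic form.
\end{enumerate}
\end{thm}

Call a foliation of a closed manifold \emph{stably non-Poisson} if its tangent field has a $C^0$-neighborhood containing the tangent field of no Poisson foliation.

\begin{thm}\label{B}
On a closed, connected, oriented $5$-manifold, every cooriented hyperplane field is homotopic to the tangent field of a foliation that is minimal, has an exact leafwise volume form, and is stably non-Poisson.
\end{thm}

If the hyperplane field is that of an almost contact structure, this foliation and all those near it are leafwise almost symplectic. This applies for instance to the homotopy class of Mitsumatsu's Poisson foliation of $S^5$. Both theorems rest on the next one, which is proved in Section~\ref{proof}.

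\begin{thm}\label{C}
A connected, noncompact symplectic $4$-manifold of bounded geometry contains no sphere of positive square.
\end{thm}

\begin{cor}\label{leaf}
On a closed manifold with a regular Poisson structure of rank four, of any codimension, every leaf that contains a sphere of positive square is compact.
\end{cor}

\begin{rmk}
The examples $\C P^2$ and $\C P^2-\{\text{point}\}$ show that neither noncompactness nor bounded geometry can be dropped from Theorem~\ref{C}. Four is the lowest leaf dimension in which Theorems~\ref{A} and~\ref{B} could hold, since oriented two-dimensional foliations are Poisson. Our method says nothing about leaves of dimension six or more. The fibers in Theorem~\ref{A} have infinite topological type, unlike those in \cite{B1}.
\end{rmk}

\section{Examples}

The examples of \cite{B1} are presented there as variations on one theme. Ours are variations on Theorem~\ref{C}. In the first two, bounded geometry comes from compactness of the ambient manifold. In the third the leaves need not have bounded geometry, and a manifold that does is assembled from pieces of different leaves.

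\subsection{Framings and volume forms}

\begin{lem}\label{vol}
Let $W$ be a compact, connected, oriented $4$-manifold, and let $\gamma$ be a $3$-form near $\partial W$ with $d\gamma>0$ and $\int_{\partial W}\gamma>0$. Then the germ of $\gamma$ along $\partial W$ extends to $W$ with $d\gamma>0$. The same holds fiberwise in a bundle of such manifolds.
\end{lem}

\begin{proof}
Take any extension $\tilde\gamma$, and a volume form $v$ equal to $d\gamma$ near $\partial W$ and of total volume $\int_{\partial W}\gamma$. Then $v-d\tilde\gamma$ has compact support in the interior and integral zero. Add a compactly supported primitive of it to $\tilde\gamma$. The condition $d\gamma>0$ is open and convex, so the fiberwise statement follows by a partition of unity on the base.
\end{proof}

Put $Y=(S^1\times S^3)\#(S^2\times S^2)$, and let $Y_0=D^4\#Y$, the sum being performed in the interior of the closed unit ball. The diagonal and antidiagonal of $S^2\times S^2$ give spheres of squares $2$ and $-2$ in $Y_0$. A \emph{framing} is a trivialization of the tangent bundle.

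\begin{lem}\label{frame}
The germ along $\partial D^4$ of any framing of $D^4$ extends to a framing of $Y_0$.
\end{lem}

\begin{proof}
The germ lets $TY_0$ descend to an oriented bundle on $Y_0/\partial Y_0=Y$. This bundle has $w_2=0$, $p_1=3\sigma(Y)=0$ and Euler number $\chi(Y)-2=0$. Oriented $4$-plane bundles on a closed oriented $4$-manifold are classified by these invariants \cite{DW}, so it is trivial.
\end{proof}

Below, $\nu$ is a positive volume form on $S^3$ of total volume one.

\subsection{First variation}

We begin with an explicit example, a modification of Hirsch's foliation \cite{Hi}. Regard $D^4$ as the unit ball of $\C^2$, and form $Y_0$ by a connected sum inside the ball of radius $1/4$. Consider the map
$$
h(w,y)=\big(w^2,\ (w/2,0)+y/8\big),\qquad w\in S^1,\ y\in\C^2 .
$$
Remove the tube $h(S^1\times\Int D^4)$ from $S^1\times Y_0$, and identify the two boundary components by $h$. The slices $\{z\}\times Y_0$, each with two balls removed, fit together into a foliation $\F$ of a closed $5$-manifold.

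The slices over $z$ and $z^2$ lie in one leaf. Hence so do the slices over $z$ and $z'$ whenever $z'/z$ is a $2^n$-th root of unity, and $\F$ is minimal. By Lemma~\ref{frame} the standard framing extends over the summand $Y$. The map $h$ preserves that framing up to a positive factor, so $T\F$ is trivial. Near the gluing hypersurface $|y|=1$, put $\gamma=(|y|-2)\nu$. Its integral over the boundary of a slice is $-1+1+1>0$, and Lemma~\ref{vol} provides an exact leafwise volume form. Yet $\F$ is stably non-Poisson, by the following proposition.

\begin{prop}\label{stable}
Let $\F$ be an oriented codimension-one foliation of a closed connected $5$-manifold, with an exact leafwise volume form. Suppose that some leaf contains a sphere of positive square, and some leaf a sphere of negative square. Then $\F$ is stably non-Poisson.
\end{prop}

\begin{proof}
No leaf is compact. Whichever orientation a leafwise symplectic form induced, one of the two spheres would contradict Corollary~\ref{leaf}. It remains to see that the hypotheses pass to any foliation $\F'$ with $T\F'$ close enough to $T\F$.

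Extend the primitive $\gamma$ to an ordinary $3$-form. Its differential is a volume form on $T\F$, hence on $T\F'$. Next, let $S$ be one of the spheres and $V$ a compact tubular neighborhood of $S$ in its leaf. As $V$ is simply connected, $\F$ is a product on some $V\times[-1,1]$. There $\F'$ is transverse to the intervals and has small slope. So the meridians of $S$ lift to paths in a leaf of $\F'$, all starting at the north pole. The lifts cover a homotopy of paths, so they have a common endpoint, and they form a graph over $S$. A neighborhood of this graph in its leaf projects diffeomorphically onto a neighborhood of $S$. The graph is thus a sphere with the same square as $S$.
\end{proof}

\subsection{Second variation}

To reach an arbitrary $5$-manifold we use two known results.
\begin{enumerate}
\item[-] (Meigniez \cite{Me}, the relative form of Theorem A.) Let $M'$ be a compact connected manifold of dimension at least four, $\xi$ a cooriented codimension-one Haefliger structure on $M'$, and $V$ a nonsingular vector field. Suppose that along $\partial M'$ the field $V$ is tangent to $\partial M'$ and positively transverse to $\xi$. Then $M'$ has a minimal foliation that agrees with $\xi$ along $\partial M'$ and is transverse to a nonsingular field homotopic to $V$ rel $\partial M'$.
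\item[-] (Sullivan \cite{Su}.) If an oriented foliation of a closed manifold has no nonzero transverse invariant measure, then some exact form is a positive volume form on its leaves.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{B}]
The Milnor fibration of $z_1^2+z_2^2+z_3^2$ gives a decomposition $S^5=W\cup(\R P^3\times D^2)$. Here $W$ fibers over $S^1$, with fiber the disc cotangent bundle of $S^2$, which contains a sphere of square $-2$. There is a nonsingular vector field on $S^5$ that is tangent to $\partial W$ and positively transverse to the fibers in $W$: on $\R P^3\times D^2$, add to the rotation field a nonsingular field of $\R P^3$, cut off away from the center of $D^2$. Removing a small open ball from the interior of $\R P^3\times D^2$ leaves a closed $5$-ball that contains $W$.

Embed two disjoint copies of this ball in the given manifold $M$, with opposite orientations, and call $W_\pm$ the copies of $W$. Since balls are contractible, a field positively transverse to the given hyperplane field is homotopic to a nonsingular field $V$ that agrees on both balls with the one just built.

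Map a neighborhood of $W_+\cup W_-$ to $S^1$ by the fibrations, and then onto a closed transversal of the Reeb foliation of $S^3$. The composite is null-homotopic, so, after shrinking the neighborhood, it extends to $M$. Pulling back the Reeb foliation gives a Haefliger structure on $M$ that extends the foliations of $W_\pm$ by fibers. Apply Meigniez's theorem to the connected manifold $M'=M-\Int(W_+\cup W_-)$, and glue $W_\pm$ back. We obtain a foliation $\F$ of $M$ in the required homotopy class.

Every leaf meets $M'$. Its closure therefore contains $M'$, and, being saturated, is all of $M$. So $\F$ is minimal. A nonzero transverse invariant measure would have full support, and its class in $H^1(M;\R)$ would be nonzero on every closed transversal. But $\partial W_+$ contains closed transversals, and they lie in a ball. Hence there is no such measure, and Sullivan's theorem gives an exact leafwise volume form. Finally, the fibers of $W_+$ and $W_-$ contain spheres whose squares have opposite signs, so Proposition~\ref{stable} applies.
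\end{proof}

\subsection{Third variation and main example}

We now prove Theorem~\ref{A}. As in \cite{B1}, hypersurfaces of a central fiber will bound different compact domains in different nearby fibers. Here there are three hypersurfaces, and the domains fit together along a trivalent tree. The branching is what removes the volume obstruction.

By a \emph{structure} on an oriented $4$-manifold we mean a positive framing together with a $3$-form $\gamma$ such that $d\gamma>0$.

\medskip\noindent
\emph{A pair of pants.} Let $P$ be $S^4$ minus three open balls, with boundary components $\Sigma_0,\Sigma_1,\Sigma_2$. Form $P^+$ by attaching a leg $(-\infty,0]\times S^3$ to $\Sigma_0$ and legs $[0,\infty)\times S^3$ to $\Sigma_1$ and $\Sigma_2$, respecting orientations. Let $s$ be the real coordinate on the legs.

A framing of $P$ determines at the three boundary components homotopy classes $\phi_0,\phi_1,\phi_2$ of framings of $\R\times S^3$. Such classes form a torsor over $\pi_3SO(4)$. As $P\simeq S^3\vee S^3$, we can change them to $\phi_0+a_1+a_2$, $\phi_1+a_1$, $\phi_2+a_2$ for any $a_1,a_2$. With $a_1=\phi_2-\phi_0$ and $a_2=\phi_1-\phi_0$ all three agree. So $P^+$ has a framing that restricts to the same translation-invariant framing on each leg.

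On the legs put $\gamma=h(s)\nu$ with $h'>0$, where $3<h<4$ on leg $0$ and $2<h<3$ on legs $1$ and $2$. Then $\int_{\partial P}\gamma>2+2-4=0$, and Lemma~\ref{vol} completes a structure on $P^+$.

For $k\geq1$ let $j=j(k)\in\{1,2\}$ have the parity of $k$. Let $P_k^\circ\subset P^+$ be obtained by deleting $\{s\geq k\}$ from leg $j$ and $\{s\leq-k\}$ from leg $0$. Let $P_k\supset P_k^\circ$ be obtained by joining these two truncated legs with a compact cylinder. The structure extends from $P_k^\circ$ to $P_k$, because the framings match and $h$ has to increase along the cylinder from a value below $3$ to a value above $3$.

\medskip\noindent
\emph{A tree of summands.} The next step supplies the spheres and makes the fibers diffeomorphic. Given a closed $4$-ball with a structure, choose three disjoint closed balls in its interior. Replace the first by $Y_0$, with a marked interior point, and extend the structure by Lemmas~\ref{vol} and~\ref{frame}. Repeat this in each of the other two balls, and so on. After $k$ rounds we have a compact manifold $G_k$, with finitely many marked points and $2^k$ unused balls. Let $G_k^\circ$ be $G_k$ minus these points and closed balls, and let $G=\bigcup_kG_k^\circ$. The inclusions of $G_k^\circ$ in $G_k$ and in $G$ preserve the structures.

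For $i=1,2$ fix a closed ball $\Delta_i$ in the part $\{0<s<1\}$ of leg $i$. Define, with $j=j(k)$,
\begin{align*}
F&=P^+\ \text{with $\Delta_1$ and $\Delta_2$ each replaced by $G$},\\
U_k&=P_k^\circ\ \text{with $\Delta_j$ replaced by $G_k^\circ$ and $\Delta_{3-j}$ by $G$},\\
W_k&=P_k\ \text{with $\Delta_j$ replaced by $G_k$ and $\Delta_{3-j}$ by $G$}.
\end{align*}
Then $U_k$ is an open subset of both $F$ and $W_k$, and the structures agree on it. In $W_k$, the hypersurfaces $\Sigma_j$ and $\Sigma_0$ bound a \emph{compact} domain $K_k$ outside $P$, and $K_k$ contains a copy of $Y_0$.

\begin{lem}\label{diffeo}
The manifolds $F$, $U_k$ and $W_k$ are all diffeomorphic.
\end{lem}

\begin{proof}
Let $\widehat G$ be $G$ with its boundary capped by a ball. Let $Z$ be one of $S^1\times S^3$, $S^2\times S^2$, $\R^4$; note that summing with $\R^4$ amounts to removing a point or a closed ball. Following one branch of the tree, we see that $\widehat G$ is obtained from some manifold by summing a copy of $Z$ at each positive integer point of a properly embedded ray. Translation along the ray shows that $\widehat G\#Z\cong\widehat G$. By construction $\widehat G\cong\widehat G\#\widehat G\#Y\#\R^4$, so also $\widehat G\#\widehat G\cong\widehat G$. Each of $F$, $U_k$, $W_k$ is a connected sum of one or two copies of $\widehat G$ and finitely many manifolds $Z$.
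\end{proof}

Choose open intervals $I_k\subset(0,1)$ with disjoint closures, converging to $0$. Define
$$
M=\Big((F\times\R)-\bigcup_k\,(F-U_k)\times\overline{I_k}\Big)\ \cup\ \bigcup_k\,(W_k\times I_k),
$$
where the pieces are glued along the sets $U_k\times I_k$. Every compact subset of $F$ lies in $U_k$ for all large $k$, so the first piece is open in $F\times\R$. Two points with the same image in $\R$ lie in a common piece, so $M$ is Hausdorff. The projection $M\to\R$ is a submersion, and each fiber is $F$, some $U_k$ or some $W_k$. Lemma~\ref{diffeo} gives i). The structures, taken independent of the real parameter on each piece, give ii) and iii). It remains to prove iv).

\begin{prop}
The foliation of $M$ by fibers has no leafwise symplectic form.
\end{prop}

\begin{proof}
Suppose that $(\omega_t)_{t\in\R}$ is one. A fixed compact neighborhood of $P$ lies in every fiber, and $\omega_t\to\omega_0$ smoothly on it as $t\to0$. Take $k$ large and $t\in I_k$. Since $H^2(S^3)=0$, on a fixed collar of $\partial K_k$ we have $\omega_0-\omega_t=d\lambda$ with $\lambda$ small in $C^1$. Cutting off $\lambda$ gives a symplectic form on $K_k$ that equals $\omega_0$ near $\partial K_k$. Do this for one odd and one even $k$, and call the resulting compact symplectic manifolds $K'$ and $K''$.

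Orient the infinite trivalent tree so that every vertex has one incoming edge and two outgoing edges, labelled $1$ and $2$. Put a copy of $(P,\omega_0)$ at each vertex. Along each edge labelled $1$, join $\Sigma_1$ at its origin to $\Sigma_0$ at its end by a copy of $K'$. Along each edge labelled $2$, do the same with $\Sigma_2$ and $K''$. The result is a connected noncompact symplectic manifold. It has bounded geometry, being built from copies of three compact pieces with fixed gluings. It contains $Y_0$, hence a sphere of square $2$ for either orientation. This contradicts Theorem~\ref{C}.
\end{proof}

\section{The obstruction}\label{proof}

\subsection{A relative form of Taubes's inequality}

Two symplectic forms $\omega_0,\omega_1$ on $X$ that agree outside a compact set have compatible almost complex structures that agree outside a compact set. The difference $c_1(\omega_0)-c_1(\omega_1)$ is thus defined as a class $c(\omega_0,\omega_1)\in H^2_c(X;\R)$. On closed manifolds with $b^+>1$, the following inequality is a consequence of \cite{T1,T2}.

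\begin{thm}\label{D}
Let $X$ be a connected noncompact $4$-manifold, and let $\omega_0,\omega_1$ be symplectic forms of bounded geometry that agree outside a compact set. Suppose that some class in $H_2(X)$ has positive square. Then
$$
\int_Xc(\omega_0,\omega_1)\wedge\omega_1\ \geq\ 0 .
$$
\end{thm}

\begin{proof}[Proof of Theorem~\ref{C}]
Suppose that there is a sphere of square $n>0$. Blow up $n+1$ points away from it, and call the result $(X,\omega)$. Tubing the sphere to $n-1$ of the exceptional spheres gives a sphere $H$ of square $1$. Let $E_1,E_2$ be the two remaining exceptional spheres, with sizes chosen so that $\omega(E_1)<\omega(E_2)$.

Let $S\subset X$ be any oriented sphere of square $\pm1$. Its tubular neighborhood is a punctured $\C P^2$ or $\overline{\C P^2}$. Complex conjugation, isotoped to be the identity near the puncture, gives a diffeomorphism $\phi$ of $X$ that is supported in this neighborhood and sends $[S]$ to $-[S]$. The class $c(\phi^*\omega,\omega)$ is a multiple of the Poincar\'e dual of $S$, and takes the value $-2c_1(S)$ on $S$. Theorem~\ref{D} therefore gives
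\begin{equation}\label{sign}
c_1(S)\,\omega(S)\,(S\cdot S)\leq0 .
\end{equation}
The number $c_1(H)$ is odd; orient $H$ so that it is positive. Then $\omega(H)\leq0$ by (\ref{sign}). The class $H+E_1-E_2$ is represented by a sphere $S$ of square $-1$, with $c_1(S)=c_1(H)>0$ and $\omega(S)<0$. This contradicts (\ref{sign}).
\end{proof}

The rest of the paper proves Theorem~\ref{D}. We place a large piece of $X$ in a closed almost complex manifold, and join Taubes's versions of the Seiberg--Witten equations for $\omega_0$ and $\omega_1$ by a path. The invariants of the closed manifold play no role, because we count only solutions with little energy far from the region where $\omega_0\neq\omega_1$. For a large perturbation, energy concentrates on holomorphic curves, as in \cite{T3,T4}. The curves that could carry energy away turn out to be rigid, and this makes the partial count invariant along the path.

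\subsection{Holomorphic cycles}

Let $(U,g,J)$ be an almost Hermitian $4$-manifold, with fundamental form $\eta=g(J\cdot,\cdot)$. A \emph{holomorphic cycle} is a closed, locally integer rectifiable $2$-current $T$ whose tangent planes are almost everywhere complex lines, with the complex orientation. Its mass measure is $\|T\|$. We use the following known facts.

\begin{enumerate}
\item[(H1)] \emph{Monotonicity.} There are $\rho_0,\hbar>0$ such that $\|T\|(B(x,\rho))\geq\hbar\rho^2$ whenever $\rho\leq\rho_0$, $T$ is a holomorphic cycle in $B(x,\rho)$ and $x\in\supp T$. This holds on any closed almost Hermitian manifold. It also holds on a symplectic manifold of bounded geometry, uniformly for compatible structures uniformly close to the given one. Indeed, in both cases small balls are uniformly bi-Lipschitz to Euclidean ones, and carry a bounded exact form that is uniformly positive on complex lines. Slicing and the isoperimetric inequality then give $m\leq C(m')^2$ for $m(\rho)=\|T\|(B(x,\rho))$.

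\item[(H2)] \emph{Regularity} (Rivi\`ere--Tian \cite{RT}; see also \cite[\S4]{DoW}). If $d\eta=0$, a holomorphic cycle is locally a finite sum of $J$-holomorphic curves with positive integer multiplicities. In particular its support is locally connected, and a compact component of the support is a finite union of closed simple curves.

\item[(H3)] \emph{Genericity} (see \cite{We}). If $d\eta=0$ and $J$ is generic among compatible structures on an open set, then all closed simple curves in that set are regular. In particular their index is nonnegative, and those of index zero are isolated, hence countable. By the adjunction formula, the index of such a curve $\Gamma$ is $2(\Gamma\cdot\Gamma+1-\mathrm{genus}(\Gamma)-2\delta)$, where the integer $\delta\geq0$ vanishes exactly when $\Gamma$ is embedded.

\item[(H4)] \emph{Compactness of Jacobians} (Parise--Pigati--Stern \cite[Theorem 1.2(i)]{PPS}). On a Hermitian line bundle over a closed oriented Riemannian manifold, let $\nabla_k$ be unitary connections and $v_k$ smooth sections with $|v_k|\leq1$. Put $f_k=iF_{\nabla_k}$. Suppose that $r_k\to\infty$ and that
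$$
\int|\nabla_kv_k|^2+r_k^{-1}|f_k|^2+r_k(1-|v_k|^2)^2
$$
is bounded. Then a subsequence of $f_k+d\operatorname{Im}(\bar v_k\nabla_kv_k)$ converges, as currents, to $2\pi$ times an integral cycle of codimension two.
\end{enumerate}

The hypothesis on $H_2(X)$ in Theorem~\ref{D} enters only through the next lemma, whose proof is McDuff's argument for ruled surfaces \cite{McD,We}.

\begin{lem}\label{ruled}
Let $(X,\omega)$ be a connected noncompact symplectic $4$-manifold of bounded geometry. If it contains an embedded symplectic sphere $S$ of square zero, then $x\cdot x\leq0$ for all $x\in H_2(X)$.
\end{lem}

\begin{proof}
Make $S$ holomorphic by a compactly supported change of $J$, and then make $J$ generic by a uniformly small perturbation. By automatic transversality, $[S]$ is still represented by an embedded holomorphic sphere. By (H1), connected curves of area at most $\omega(S)$ have bounded diameter, so Gromov compactness applies to those that meet a given compact set.

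Simple spheres have $c_1\geq1$, and $c_1(S)=2$. By adjunction and positivity of intersections, a stable sphere in the class $[S]$ is either embedded, or the union of two embedded spheres of square $-1$ meeting once. Distinct such curves are disjoint, and the nodal ones form a locally finite family. Let $Z$ be the union of the nodal ones. By automatic transversality the embedded ones are the fibers of an $S^2$-bundle on a nonempty open subset of $X-Z$. By compactness this subset is closed in the connected manifold $X-Z$, hence equal to it. The base is a connected noncompact surface, so $H_2(X-Z)$ is generated by $[S]$.

There are fibers outside every compact set, so $x\cdot S=0$. Choose one component $A$ in each nodal curve and form the finite sum $x'=x+\sum(x\cdot A)A$. It is orthogonal to all irreducible components of $Z$, so it comes from $H_2(X-Z)$. Thus $0=x'\cdot x'=x\cdot x+\sum(x\cdot A)^2$.
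\end{proof}

\subsection{The equations on an almost Hermitian manifold}

In this subsection $\eta$ is \emph{not} assumed closed. See \cite{Mo} for the basic theory of the Seiberg--Witten equations. The canonical spin$^c$ structure of $(U,g,J)$ has a unit positive spinor $u$ with $\cl(\eta)u=-2iu$, where $\cl$ is Clifford multiplication. The map $a\mapsto i\cl(a)u$ is an isomorphism from real $1$-forms to negative spinors. So there is a unique spin$^c$ connection for which $Du=0$, and we call it canonical.

Let $L$ be a Hermitian line bundle and $r\geq1$. For a unitary connection $\nabla$ on $L$, with $f=iF_\nabla$, and a section $\psi$ of $S^+\otimes L$, Taubes's equations are
\begin{equation}\label{SW}
D\psi=0,\qquad-i\cl(f^+)=r\big(q(\psi)-q(u)\big),
\end{equation}
where $q(\psi)=\psi\psi^*-\frac12|\psi|^2$. Write $\psi=u\otimes\alpha+\beta$ with $\beta\perp u$. Then
\begin{gather}
\ang{f,\eta}=\tfrac r2(1-|\alpha|^2+|\beta|^2),\qquad|f^{0,2}|\leq Cr|\alpha||\beta|,\label{curv}\\
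2|q(\psi)-q(u)|^2=(1-|\alpha|^2)^2+|\beta|^2(2+2|\alpha|^2+|\beta|^2).\label{pot}
\end{gather}
On a closed manifold, the Weitzenb\"ock formula at a maximum of $|\psi|$ bounds $|\psi|$ independently of $r$. In general we assume such a bound. Constants $C$ may depend on it and, locally uniformly, on $(g,J)$, but not on $r$. Put
$$
e=|\nabla\alpha|^2+\tfrac r2(1-|\alpha|^2)^2,\qquad b=|\nabla\beta|^2+r|\beta|^2,\qquad\hat e=e+b+r^{-1}|f|^2,
$$
$$
j=\operatorname{Im}(\bar\alpha\nabla\alpha),\qquad\Theta=f+dj=i\nabla\alpha\wedge\overline{\nabla\alpha}+(1-|\alpha|^2)f .
$$

\begin{lem}\label{est}
A solution of \eqref{SW} satisfies
\begin{equation}\label{point}
|\bar\partial\alpha|^2\leq Cb,\qquad|\ang{\Theta,\eta}-e|\leq Cb,\qquad|\Theta^{0,2}|\leq C\sqrt{eb},
\end{equation}
and, for every compactly supported cutoff function $\chi$,
\begin{equation}\label{beta}
\int\chi^2b\ \leq\ \frac{C_\chi}r\int_{\supp\chi}(e+b).
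\end{equation}
\end{lem}

\begin{proof}
The Dirac equation reads $\cl(\nabla\alpha)u+D\beta=0$, and $|\cl(\nabla\alpha)u|^2=2|\bar\partial\alpha|^2$. This gives the first estimate. By (\ref{curv}),
$$
\ang{\Theta,\eta}=|\nabla\alpha|^2-2|\bar\partial\alpha|^2+\tfrac r2(1-|\alpha|^2)(1-|\alpha|^2+|\beta|^2),
$$
while $\Theta^{0,2}=i\bar\partial\alpha\wedge\overline{\partial\alpha}+(1-|\alpha|^2)f^{0,2}$. The other two estimates in (\ref{point}) follow.

The Weitzenb\"ock formula is $D^2=\nabla^*\nabla+R-i\cl(f^+)$, where $R$ depends only on $(g,J)$. Since $Du=0$ we have $\nabla^*\nabla u+Ru=0$. So every configuration satisfies
\begin{equation}\label{weitz}
D^2\psi=u\otimes\nabla^*\nabla\alpha-2\sum_l\nabla_lu\otimes\nabla_l\alpha+\nabla^*\nabla\beta+R\beta-i\cl(f^+)\psi .
\end{equation}
For a solution, the left side vanishes, and the component of the last term orthogonal to $u$ is $\frac r2(1+|\psi|^2)\beta$. Pairing with $\chi^2\beta$ gives
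$$
\int\chi^2\big(|\nabla\beta|^2+\tfrac r2|\beta|^2\big)\leq C\int\chi^2\big(|\nabla\alpha||\beta|+|\beta|^2\big)+2\int|\chi||d\chi||\nabla\beta||\beta| .
$$
Young's inequality and $|\beta|^2\leq b/r$ now give (\ref{beta}).
\end{proof}

The next statement is a weak, local substitute for Taubes's convergence theorem \cite{T3}. (For closed symplectic manifolds, the equations are also compared with the abelian Higgs energy in \cite{Sh}.)

\begin{lem}\label{limit}
Let $(g_k,J_k)\to(g,J)$ smoothly on compact subsets of $U$. Consider solutions of \eqref{SW} for these structures, with $r_k\to\infty$, with $|\psi_k|$ uniformly bounded, and with $\hat e_k$ bounded in $L^1_{\rm loc}$. Then along a subsequence there is a holomorphic cycle $T$ such that $f_k\to2\pi T$ as currents, $e_k\to2\pi\|T\|$ as measures, and $b_k\to0$ in $L^1_{\rm loc}$.
\end{lem}

\begin{proof}
The last assertion follows from (\ref{beta}). As $|\Theta_k|\leq C\hat e_k$, a subsequence of $\Theta_k$ converges to a closed current $2\pi T$ of locally finite mass.

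The form $\bar\alpha_k\nabla\alpha_k=\frac12d|\alpha_k|^2+ij_k$ is bounded in $L^2_{\rm loc}$. Its real part tends weakly to zero, since $|\alpha_k|^2\to1$. Its $(0,1)$-part tends to zero by (\ref{point}). Hence $j_k\to0$ weakly, and $f_k\to2\pi T$.

We next show that $T$ is integer rectifiable. Put $v_k=2\alpha_k/(1+|\alpha_k|^2)$. Then $|v_k|\leq1$, and the integrand in (H4) is at most $C\hat e_k$. Moreover
$$
|\operatorname{Im}(\bar v_k\nabla v_k)-j_k|\leq C\big|1-|\alpha_k|^2\big||\nabla\alpha_k|\leq Cr_k^{-1/2}e_k ,
$$
so the Jacobians of the $v_k$ also converge to $2\pi T$. Fix a closed coordinate cube $[0,1]^4$ in $U$, trivialize $L$ over it, and let the flat torus $(\R/2\Z)^4$ fold onto it. For each $k$, smooth the folding map in a neighborhood of the creases without increasing its Lipschitz constant, and pull back $(v_k,\nabla_k)$. If these neighborhoods shrink fast enough, the pulled-back pairs have bounded energy. By (H4), $T$ is integer rectifiable in the interior of the cube.

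Finally, (\ref{point}) shows that $T$ annihilates forms of types $(2,0)$ and $(0,2)$, and that the measure $2\pi\,T\wedge\eta$ is the limit of $e_k\geq0$. The first fact says that almost every tangent plane of $T$ is a complex line. The second says that it has the complex orientation, so that $T\wedge\eta=\|T\|$.
\end{proof}

When $L$ is trivial there is the \emph{trivial solution} $\nabla=d$, $\psi=u$. On a closed symplectic manifold it is the only one for large $r$ \cite{T1}. When $\eta$ is not closed, we show that it is still the only one of small energy.

\begin{lem}\label{unique}
Let $U$ be closed and connected, and $L$ trivial. There is $m_0>0$ such that, for all large $r$, every solution of \eqref{SW} with $\int e\leq m_0$ is gauge equivalent to the trivial one. For large $r$ the trivial solution is a regular point of the moduli space, whose expected dimension is zero.
\end{lem}

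\begin{proof}
Put $m=\int e$. For large $r$, (\ref{beta}) with $\chi=1$ gives $\int b\leq Cm/r$. As $f$ is exact, $\int|f|^2=2\int|f^+|^2$. With (\ref{pot}) and (\ref{point}) this yields
\begin{equation}\label{lower}
\int\hat e\leq Cm,\qquad m\leq2\int\Theta\wedge\eta .
\end{equation}

Let $Z=\{|\alpha|\leq\frac12\}$. We claim that there is $c>0$ such that, for large $r$,
$$
\int_{B(x,r^{-1/2})}\hat e\geq c/r\qquad\text{for all }x\in Z .
$$
If not, multiply the metrics by $r$. This gives a sequence of solutions with parameter $1$ on unit balls, with geometry tending to the flat one, with $\int\hat e\to0$ and with $|\alpha|\leq\frac12$ at the center. In Coulomb gauge the connection forms tend to zero in $L^2_1$. Since $f^+$ and $\psi$ are bounded, interior elliptic estimates bound first the connection forms and then the spinors in $L^p_1$, for every finite $p$. So the $\alpha$ are equicontinuous near the center. As $|\alpha|\to1$ in $L^2$, this is a contradiction, and the claim holds. Taking a maximal disjoint family of such balls, we find that $Z$ is covered by at most $Crm$ balls of radius $2r^{-1/2}$.

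Choose a smooth function $h$ on $[0,\infty)$ with $h(s)=1/s$ for $s\geq\frac14$, and put $\Theta'=f+d(h(|\alpha|^2)j)$. Where $\alpha\neq0$ we have $d(j/|\alpha|^2)=-f$. So the closed form $\Theta'$ is supported in $Z$. On $Z$ we have $r\leq Ce$, hence $|\Theta'|\leq C(|f|+|\nabla\alpha|^2)\leq C\hat e$. Also
\begin{equation}\label{diff}
\Big|\int(\Theta-\Theta')\wedge\eta\Big|=\Big|\int\big(1-h(|\alpha|^2)\big)j\wedge d\eta\Big|\leq Cr^{-1/2}m .
\end{equation}

Write $\eta$ once and for all as a finite sum of forms $\phi\,dx\wedge dy$, where $x,y$ are two of the coordinates of a chart and $\phi$ has compact support in that chart. By the covering above, the projection of $Z\cap\supp\phi$ to the $(x,y)$-plane is covered by discs of total area at most $Cm$. Choose a smooth compactly supported function $\kappa$ on the plane, equal to $1$ on this projection, with $0\leq\kappa\leq1$ and $\int\kappa\leq Cm$. Convolution with the gradient of the logarithmic kernel gives a $1$-form $\lambda$ with $d\lambda=\kappa\,dx\wedge dy$ and
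$$
|\lambda(z)|\leq\frac1{2\pi}\int\frac{\kappa(z')}{|z-z'|}\,dz'\leq C\sqrt m .
$$
Therefore
$$
\Big|\int\Theta'\wedge\phi\,dx\wedge dy\Big|=\Big|\int\Theta'\wedge\phi\,d\lambda\Big|=\Big|\int\Theta'\wedge d\phi\wedge\lambda\Big|\leq Cm^{3/2}.
$$
With (\ref{lower}) and (\ref{diff}), this gives $m\leq C(r^{-1/2}+\sqrt m)\,m$. So $m=0$ if $m_0$ is small and $r$ large. Then $\beta=0$ and $\alpha$ is parallel of unit length, as required.

The expected dimension is the Euler number of $S^+$, which vanishes because $u$ has no zeros. It remains to show that the linearized equations have no kernel modulo gauge. Let the variations of $\nabla$, $\alpha$, $\beta$ be $-ia$, $s$, $\dot\beta$. After an infinitesimal gauge transformation, $s$ is real. With $\xi=ds-ia$, the linearized equations give $\cl(\xi)u+D\dot\beta=0$ and $\ang{da,\eta}=-rs$. They also say that the component of $-i\cl(d^+a)u$ orthogonal to $u$ is $r\dot\beta$. Linearizing (\ref{weitz}) and pairing with $\dot\beta$, we get, for large $r$,
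$$
\int|\nabla\dot\beta|^2+r|\dot\beta|^2\leq\frac Cr\int|\xi|^2,\qquad\text{hence}\qquad\int|\xi^{0,1}|^2\leq\frac Cr\int|\xi|^2 .
$$
Now $-2\,d(sa)=i\xi\wedge\bar\xi-2s\,da$, and $|a|\leq|\xi|$. Thus
$$
\int|\xi|^2-2|\xi^{0,1}|^2+2rs^2=-2\int d(sa)\wedge\eta\leq C\int|s||\xi| .
$$
For large $r$ this forces $\xi=0$ and $s=0$, and then $a=0$ and $\dot\beta=0$.
\end{proof}

\subsection{A path of equations}

We return to the setting of Theorem~\ref{D}. Choose structures $J_0,J_1$ compatible with $\omega_0,\omega_1$, with metrics $g_0,g_1$. Arrange that outside a compact set $N_0$ both triples equal one triple $(\omega,J,g)$ of bounded geometry. Put $g_t=(1-t)g_0+tg_1$.

\begin{lem}\label{hodge}
There is a smooth path of closed, $g_t$-self-dual forms $\Omega_t$, with $\Omega_0=\omega_0$ and $\Omega_1=\omega_1$, such that $|\Omega_t-\omega|\to0$ at infinity, uniformly in $t$.
\end{lem}

\begin{proof}
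Let $\mathcal Z$ be the Hilbert space of closed $L^2$ two-forms. Let $\Pi_t:\mathcal Z\to L^2(\Lambda^-_{g_t})$ take the anti-self-dual part. On the closure of $d\Omega^1_c(X)$ we have $\|\theta\|^2=2\|\Pi_t\theta\|^2$, so the image of this closure is closed. An anti-self-dual form orthogonal to that image is coclosed, hence closed, and is its own image under $\Pi_t$. So $\Pi_t$ is onto. After identifying the bundles $\Lambda^-_{g_t}$, it has the right inverse $\Pi_t^*(\Pi_t\Pi_t^*)^{-1}$, which is smooth in $t$.

The anti-self-dual part of $\sigma_t=(1-t)\omega_0+t\omega_1$ has compact support, and vanishes for $t=0,1$. Let $\theta_t$ be its image under the right inverse, and put $\Omega_t=\sigma_t-\theta_t$. This form is closed and self-dual, and it is smooth in all variables by elliptic regularity. Outside $N_0$ the form $\theta_t$ is harmonic. The Bochner formula and bounded geometry give $|\theta_t(x)|\leq C\|\theta_t\|_{L^2(B(x,1))}$ far from $N_0$. The right side tends to zero at infinity uniformly in $t$, since the $\theta_t$ form a compact subset of $L^2$.
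\end{proof}

We now make a series of choices. Their order matters: the constant $C_0$ below is fixed before the piece of $X$ that we close up.

\medskip\noindent
\emph{The perturbation.} Choose compact domains $N_1\subset N_2\subset N_3$, with each $N_i$ ($i\geq0$) in the interior of the next. Take $N_1$ so large that $|\Omega_t-\omega|\leq1/100$ outside a compact subset of $\Int N_1$. Interpolating with a cutoff function, define a self-dual form $\eta_t$ that equals $\Omega_t$ on $N_2$ and equals $\omega$ outside a compact subset of $\Int N_3$. Rescale $g_t$ conformally so that $|\eta_t|=\sqrt2$ outside $\Int N_1$, with no change for $t=0,1$ or outside $N_3$. Outside $\Int N_1$, the form $\eta_t$ is then the fundamental form of an almost Hermitian structure $(g_t,J_t)$, and
\begin{equation}\label{tame}
\Omega_t(v,J_tv)\geq\tfrac12|v|^2,
\end{equation}
with room to spare. For $t=0,1$ we have $\eta_t=\omega_t$ everywhere.

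Take the canonical spin$^c$ structure of $(g_0,J_0)$, with its spinor $u_0$. Transport it to the metrics $g_t$ by the positive symmetric isometries between them, and put $Q_t=\frac i4\cl(\eta_t)$. Outside $\Int N_1$, this endomorphism of $S^+$ has eigenvalues $\pm\frac12$ and is close to $Q_0=q(u_0)$. Let $u_t$ be the normalized projection of $u_0$ to its positive eigenline. Then $Q_t=q(u_t)$ there, and $u_t$ identifies our spin$^c$ structure with the canonical one of $(g_t,J_t)$. Choose a smooth path of spin$^c$ connections $A_t$ that are canonical outside $\Int N_1$, with $A_0$ canonical everywhere.

For $t=1$ the positive eigenline $L$ of $Q_1$ is defined on all of $X$, and $u_1$ trivializes it outside $N_1$. Our spin$^c$ structure is the canonical one of $(g_1,J_1)$ twisted by $L$. The connection $A_1$ corresponds to a connection on $L$ that is trivial outside $N_1$; let $f_L$ be $i$ times its curvature. Comparing determinant lines gives
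\begin{equation}\label{class}
c(\omega_0,\omega_1)=[f_L/\pi]\in H^2_c(X;\R).
\end{equation}
Let $\mu$ be the endomorphism $-i\cl(f_L^+)$ of $S^+$, computed with $g_1$. For a real $1$-form $a$, with $A=A_t-ia$ and $f=da$, consider the equations
\begin{equation}\label{path}
D_A\psi=0,\qquad-i\cl(f^+)+t\mu=r\big(q(\psi)-Q_t\big).
\end{equation}
Outside $N_1$ they are the equations (\ref{SW}) for the trivial bundle. For $t=0$ this is so everywhere. For $t=1$ they are everywhere the equations (\ref{SW}) for the bundle $L$, with $f+f_L$ in place of $f$.

\medskip\noindent
\emph{The constant $C_0$.} Put $w=|\nabla_A\psi|^2+r|q(\psi)-Q_t|^2$. Fix a function $0\leq\chi\leq1$ that equals $1$ near $N_1$ and is supported in $\Int N_2$. We have $\operatorname{tr}(-i\cl(f^+)Q_t)=-\ang{f,\eta_t}$, so a solution of (\ref{path}) satisfies
$$
\ang{-i\cl(f^+)\psi,\psi}=r|q(\psi)-Q_t|^2-t\operatorname{tr}\big(\mu(q(\psi)-Q_t)\big)-\ang{f,\eta_t}.
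$$
Pair the Weitzenb\"ock formula with $\chi\psi$ and integrate by parts. The term containing $d\chi$ is $\frac12\int|\psi|^2\Delta\chi$, so
$$
\int\chi w\leq\int\chi f\wedge\Omega_t+C\int_{N_2}(1+|\psi|^2).
$$
As $|\psi|^2=\sqrt2|q(\psi)|\leq C(1+w/r)$, we obtain
\begin{equation}\label{core}
\int\chi w\ \leq\ \int\chi f\wedge\Omega_t+C_0+\frac{C_0}r\int_{N_2}w ,
\end{equation}
where $C_0$ depends only on the data on $N_2$. These data will not change again.

\medskip\noindent
\emph{The domain.} By (H1) there is a compact set $N_4\supset N_3$ with the following property, valid for $J$ and for all compatible structures uniformly close to it:
\begin{quote}
$(*)$\quad if a holomorphic cycle in $X-N_3$ has mass at most $C_0/\pi$, then every component of its support that is not contained in $N_4$ is compact.
\end{quote}
Indeed, a component that ran from outside $N_4$ to the vicinity of $N_3$, or to infinity, would pass through the centers of too many disjoint balls of radius $\rho_0$. Choose compact connected domains $N_5$ and $N_6$ with $N_4\subset\Int N_5$ and $N_5\subset\Int N_6$. Perturb $J$ on $\Int N_6-N_3$, among $\omega$-compatible structures, so that (H3) holds there, and change the metric accordingly. Take the perturbation small enough to preserve (\ref{tame}) and $(*)$.

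\begin{lem}\label{close}
A neighborhood of $N_6$ in $(X,g_0,J_0)$ embeds in a closed connected almost Hermitian manifold $\widehat X$ that admits a smooth map $p:\widehat X\to X$ equal to the identity on $N_6$.
\end{lem}

\begin{proof}
Take a slightly larger domain $N$ and form its double $\partial(N\times[0,1])$. The stable tangent bundle of the double is pulled back from $N$, so the spin$^c$ structure extends; extend the metric too. The only obstruction to extending $u_0$ without zeros over the second half is the Euler number $(c_1^2-2\chi_{\rm top}-3\sigma)/4$ of $S^+$. A connected sum with the spin manifold $S^1\times S^3$ raises this number by one, and a sum with $S^2\times S^2$ lowers it by one. After such sums in the second half, $u_0$ extends to a unit spinor, which defines the almost complex structure. The map $p$ collapses the new summands and folds the double onto $N$, and is then smoothed away from $N_6$.
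\end{proof}

Outside $N_3$ all our data are canonical and independent of $t$. So they extend to $\widehat X$, and from now on we study (\ref{path}) on $\widehat X$. The fundamental form need not be closed outside $N_6$. As before, the maximum principle bounds $|\psi|$ independently of $r$ and $t$. Wherever (\ref{path}) has the form (\ref{SW}), it follows from (\ref{pot}) that
\begin{equation}\label{compare}
e+b\leq C(w+1),\qquad w\leq C(e+b+1).
\end{equation}

\subsection{Isolating part of the moduli space}

Fix a function $0\leq\zeta\leq1$ on $\widehat X$ that vanishes on $N_4$ and equals $1$ on a neighborhood of $\widehat X-\Int N_5$. Define two gauge-invariant continuous functions of $(t,a,\psi)$:
$$
\E=\int_{\widehat X}w,\qquad\Phi=\int_{\widehat X}\zeta e .
$$
By (H1) there is $\eps_0>0$ such that any holomorphic cycle $T$ in $\widehat X-N_3$ with $2\pi\int\zeta\,d\|T\|\leq\eps_0$ is supported in $N_5$. Consider the numbers
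\begin{equation}\label{values}
2\pi\sum_im_i\int_{\Gamma_i}\zeta\,\omega ,
\end{equation}
where the sum is finite, the $m_i$ are positive integers, and the $\Gamma_i$ are closed simple curves of index zero in $\Int N_6-N_3$. By (H3) there are only countably many such numbers. \emph{Fix $\eps\in(0,\eps_0)$ different from all of them.}

\begin{prop}\label{isolate}
There is a constant $C_1$ with the following property. Any sequence of solutions of \eqref{path} with $r_k\to\infty$, with $\E_k$ bounded and with $\Phi_k\leq\eps$ has a subsequence along which
$$
\limsup\E_k\leq C_1,\qquad\lim\Phi_k<\eps,
$$
and along which $f_k\to0$ as currents on $\widehat X-N_5$.
\end{prop}

\begin{proof}
We may assume that $t_k\to t$. Since $f_k$ is exact, $\int|f_k|^2=2\int|f_k^+|^2\leq C(r_k\E_k+1)$. Together with (\ref{compare}), this lets us apply Lemma~\ref{limit} on $\widehat X-N_1$. Let $T$ be the limiting cycle. Then $\lim\Phi_k=2\pi\int\zeta\,d\|T\|\leq\eps$, so $T$ is supported in $N_5$. This proves the last assertion.

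The form $p^*\Omega_{t_k}$ is closed, so $\int f_k\wedge p^*\Omega_{t_k}=0$. By (\ref{tame}),
$$
\lim\int\chi f_k\wedge\Omega_{t_k}=-2\pi\,T\big((1-\chi)\Omega_t\big)\leq-\pi\int(1-\chi)\,d\|T\| .
$$
Inserting this in (\ref{core}) gives
\begin{equation}\label{budget}
\limsup\int\chi w_k+\pi\int(1-\chi)\,d\|T\|\ \leq\ C_0 .
\end{equation}
On the other hand, (\ref{compare}) and Lemma~\ref{limit} give
$$
\limsup\int(1-\chi)w_k\leq C\Big(1+\int(1-\chi)\,d\|T\|\Big).
$$
So $\limsup\E_k$ is at most a constant $C_1$ that does not depend on the sequence.

It remains to show that $\lim\Phi_k\neq\eps$. By (\ref{budget}), the mass of $T$ outside $N_3$ is at most $C_0/\pi$. Let $Z$ be a component of $\supp T-N_3$ on which $\zeta$ is not identically zero. By $(*)$ it is compact, and by (H1) there are finitely many such components. By (H2), on a neighborhood of $Z$ we have $T=\sum m_i\Gamma_i$, with distinct closed simple curves $\Gamma_i$ and $m_i>0$. Let $\theta_i$ be a closed form Poincar\'e dual to $\Gamma_i$ and supported in this neighborhood. As $f_k$ is exact,
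$$
\Gamma_i\cdot\sum_lm_l\Gamma_l=T(\theta_i)=\frac1{2\pi}\lim\int f_k\wedge\theta_i=0 .
$$
Positivity of intersections gives $\Gamma_i\cdot\Gamma_i\leq0$. By the index formula in (H3), either $\Gamma_i$ has index zero, or it is an embedded sphere of square zero. Lemma~\ref{ruled} excludes the second case. So $\lim\Phi_k$ is one of the numbers (\ref{values}), and differs from $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}]
Let $\mathcal M_r$ be the set of gauge classes of solutions $(t,a,\psi)$ of (\ref{path}) on $\widehat X$ such that
\begin{equation}\label{region}
\E\leq C_1+1,\qquad\Phi\leq\eps .
\end{equation}
It is compact, being closed in the usual parametrized moduli space of a closed manifold. By Proposition~\ref{isolate}, for all large $r$ both inequalities are strict on $\mathcal M_r$. For large $r$ no configuration satisfying (\ref{region}) is reducible, since $\psi=0$ gives $\E=r\int|Q_t|^2$.

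Consider a sequence of elements of $\mathcal M_{r_k}$ with $r_k\to\infty$, all lying over the same endpoint $t\in\{0,1\}$. Lemma~\ref{limit} now applies on the whole of $\widehat X$. Along a subsequence, $f_k+tf_L\to2\pi T$ for a $J_t$-holomorphic cycle $T$. By Proposition~\ref{isolate}, $T$ is supported in $N_5$, where the fundamental form is $\omega_t=p^*\omega_t$. Since $f_k$ is exact,
\begin{equation}\label{final}
\lim\int_{\widehat X}e_k=2\pi\,T(p^*\omega_t)=t\int_Xf_L\wedge\omega_t .
\end{equation}

For $t=0$ the limit is zero. By Lemma~\ref{unique}, for large $r$ the only possible point of $\mathcal M_r$ over $t=0$ is the trivial solution, and it is regular. It does belong to $\mathcal M_r$: it has $\Phi=0$, and its energy $\E$ does not depend on $r$, so is at most $C_1$ by Proposition~\ref{isolate}.

Fix a large $r$, and suppose that $\mathcal M_r$ has no point over $t=1$. Add to the curvature equation a small generic path of self-dual forms, vanishing at $t=0,1$. By compactness, the perturbed solutions that satisfy (\ref{region}) still satisfy it strictly. By the Sard--Smale theorem they form a compact $1$-manifold. Its boundary is a single point, which is impossible.

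So $\mathcal M_r$ has a point over $t=1$ for every large $r$. Then (\ref{final}) gives $\int_Xf_L\wedge\omega_1\geq0$. By (\ref{class}), this is the required inequality.
\end{proof}

\begin{thebibliography}{99}

\bibitem{B1} M. Bertelson, Foliations associated to regular Poisson structures, \emph{Commun. Contemp. Math.} 3 (2001); arXiv:math/0010191.

\bibitem{B2} M. Bertelson, A h-principle for open relations invariant under foliated isotopies, \emph{J. Symplectic Geom.} 1 (2002).

\bibitem{BM} M. Bertelson and G. Meigniez, Conformal symplectic structures, foliations and contact structures, arXiv:2107.08839.

\bibitem{DoW} A. Doan and T. Walpuski, Castelnuovo's bound and rigidity in almost complex geometry, arXiv:1809.04731.

\bibitem{DW} A. Dold and H. Whitney, Classification of oriented sphere bundles over a 4-complex, \emph{Ann. of Math.} 69 (1959).

\bibitem{FF} R. L. Fernandes and P. Frejlich, An h-principle for symplectic foliations, \emph{Int. Math. Res. Not.} (2012).

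\bibitem{GNT} F. Gironella, K. Niederkr\"uger and L. Toussaint, Vanishing cycles of symplectic foliations, arXiv:2410.07090.

\bibitem{GT} F. Gironella and L. Toussaint, Existence of conformal symplectic foliations on closed manifolds, arXiv:2111.00550.

\bibitem{Gr} M. Gromov, Stable mappings of foliations into manifolds, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 33 (1969).

\bibitem{Hi} M. Hirsch, A stable analytic foliation with only exceptional minimal sets, in \emph{Dynamical Systems, Warwick 1974}, Lecture Notes in Math. 468, Springer, 1975.

\bibitem{HL} J. Hom and T. Lidman, A note on positive definite, symplectic four-manifolds, arXiv:1510.00373.

\bibitem{KM} P. Kronheimer and T. Mrowka, Monopoles and contact structures, \emph{Invent. Math.} 130 (1997).

\bibitem{McD} D. McDuff, The structure of rational and ruled symplectic 4-manifolds, \emph{J. Amer. Math. Soc.} 3 (1990).

\bibitem{Me} G. Meigniez, Regularization and minimization of codimension-one Haefliger structures, \emph{J. Differential Geom.} 107 (2017); arXiv:0904.2912.

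\bibitem{Mi} Y. Mitsumatsu, Leafwise symplectic structures on Lawson's foliation, \emph{J. Symplectic Geom.} 16 (2018); arXiv:1101.2319.

\bibitem{Mo} J. Morgan, \emph{The Seiberg--Witten Equations and Applications to the Topology of Smooth Four-Manifolds}, Princeton Univ. Press, 1996.

\bibitem{PPS} D. Parise, A. Pigati and D. Stern, Convergence of the self-dual $U(1)$-Yang--Mills--Higgs energies to the $(n-2)$-area functional, \emph{Comm. Pure Appl. Math.} 77 (2024); arXiv:2103.14615.

\bibitem{RT} T. Rivi\`ere and G. Tian, The singular set of 1-1 integral currents, \emph{Ann. of Math.} 169 (2009); arXiv:math/0310052.

\bibitem{Sh} T. Shibata, Symplectic capacities and Weyl laws from Abelian Higgs min max theory, arXiv:2610.34062.

\bibitem{Su} D. Sullivan, Cycles for the dynamical study of foliated manifolds and complex manifolds, \emph{Invent. Math.} 36 (1976).

\bibitem{T1} C. H. Taubes, The Seiberg--Witten invariants and symplectic forms, \emph{Math. Res. Lett.} 1 (1994).

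\bibitem{T2} C. H. Taubes, More constraints on symplectic forms from Seiberg--Witten invariants, \emph{Math. Res. Lett.} 2 (1995).

\bibitem{T3} C. H. Taubes, SW $\Rightarrow$ Gr: from the Seiberg--Witten equations to pseudo-holomorphic curves, \emph{J. Amer. Math. Soc.} 9 (1996).

\bibitem{T4} C. H. Taubes, Seiberg--Witten invariants and pseudo-holomorphic subvarieties for self-dual, harmonic 2-forms, \emph{Geom. Topol.} 3 (1999).

\bibitem{We} C. Wendl, \emph{Holomorphic Curves in Low Dimensions}, Lecture Notes in Math. 2216, Springer, 2018.

\end{thebibliography}

\end{document}
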